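\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Open Question}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\BPP}{\mathsf{BPP}}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}

\title{\textbf{Can You Beat a Random Guess for Remotest String?}\\[.5ex]
\large The Covering Radius of Codes and Euclidean Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
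\maketitle

\begin{abstract}
\noindent
The \emph{Remotest String} problem asks for a point as far as possible from a given set $X$. When $X$ is a linear code or a lattice, the optimal distance is called the \emph{covering radius}, and a uniformly random point achieves half of it with probability at least $1/2$. We ask how much better one can do, even with the help of a SAT oracle, and prove two results:
\begin{itemize}
\item For \emph{linear codes} over any fixed field, approximating the covering radius within $2-\epsilon$ is $\Pi_2$-hard for every $\epsilon>0$. The factor is sharp, because at factor $2$ the problem is in $\AM$. Guruswami, Micciancio and Regev had proved $\Pi_2$-hardness for some constant larger than $1$.
\item For \emph{lattices} in the \emph{Euclidean} norm, approximating the covering radius within some constant $\gamma>1$ is $\Pi_2$-hard. Haviv and Regev had proved this for $\ell_p$ norms with sufficiently large $p$, leaving the Euclidean case open.
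\end{itemize}
Thus, unless the polynomial hierarchy collapses, no efficient algorithm with a SAT oracle improves on the ratio of a random guess for codes, and none gives an approximation scheme for Euclidean lattices.
\end{abstract}

\section{Introduction}

How far can a point be from a given set? For a set of strings $X\subseteq\Sigma^n$ under the Hamming distance this is the \emph{Remotest String} problem, the dual of Closest String. Abboud, Fischer, Goldenberg, Karthik and Safier~\cite{AFGKS} studied both problems for explicitly listed sets, and asked whether the obvious algorithms for them can be improved.

As they point out, Remotest String has mostly been studied for sets that are far too large to list, namely linear codes and lattices. The optimal distance is then the \emph{covering radius}. It measures the worst-case error of a code or lattice used as a quantizer~\cite{CHLL,CS}, and it governs a worst-case to average-case reduction for lattice problems~\cite{Mic}. For these sets the problem gains a quantifier. The covering radius is at most $R$ if \emph{for every} point \emph{there exists} an element of $X$ within distance $R$. Its natural home is therefore the class $\Pi_2$, and for codes its exact computation is $\Pi_2$-complete~\cite{McL}.

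There is an obvious algorithm here too: output a random point. Let $x^*$ be a remotest point and let $y$ be uniform modulo $X$. Then $x^*-y$ is also uniform, and since $X$ is a group,
\[
 d(x^*,X)\le d(y,X)+d(x^*-y,X).
\]
So with probability at least $1/2$ the point $y$ is a $2$-approximation. Guruswami, Micciancio and Regev~\cite{GMR} used this to put the factor-$2$ problem in $\AM$, for both codes and lattices. At factor $2$ it is therefore not $\Pi_2$-hard unless the polynomial hierarchy collapses. Their work left two basic questions:
\begin{center}
\emph{For linear codes, is $2$ the factor at which the second quantifier disappears?}\\[.3ex]
\emph{For Euclidean lattices, is the second quantifier needed at all?}
\end{center}
We answer both questions affirmatively. The lower bounds for continuous Remotest String in~\cite{AFGKS} assume the Strong Exponential Time Hypothesis, a refutation of which has since been announced~\cite{OAI}. Our theorems are ordinary polynomial-time reductions and use no such hypothesis.

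\subsection{Linear Codes}

For codes of length $n$, the covering radius can be approximated within $O(\log n)$ in polynomial time. It is $\NP$-hard to approximate within every constant, and $\Pi_2$-hard to approximate within \emph{some} constant larger than $1$~\cite{GMR}. Our first result raises the last constant all the way to $2$.

\begin{theorem}[Covering Radius of Codes]\label{thm:codes}
For every fixed finite field and every $\epsilon>0$, approximating the covering radius of a linear code within $2-\epsilon$ is $\Pi_2$-hard. This holds even if the parity-check matrix has $O_\epsilon(1)$ nonzero entries in each row and column.
\end{theorem}

A SAT oracle can compute the distance from any given string to the code. Hence the theorem also applies to the task of finding a remote string.

\begin{corollary}[Guessing Is Optimal]\label{cor:guess}
Let $\epsilon>0$. Unless the polynomial hierarchy collapses to $\BPP^{\NP}$, no randomized polynomial-time algorithm with a SAT oracle can find, with constant probability, a string whose distance from a given linear code is at least $1/(2-\epsilon)$ times the covering radius.
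\end{corollary}

The difficulty is that the gap cannot be amplified by a generic product, since it can never exceed $2$. In our reduction, a syndrome specifies the values of the universal variables, in many small pieces. Expressing a piece truthfully costs one column of the parity-check matrix, and lying about it costs two. To approach the factor $2$, we must catch a prover who lies about \emph{almost all} pieces. At the same time an honest prover must handle \emph{every} syndrome, including those that encode nothing. We meet both requirements with a list-decodable code and a local test that excuses rare symbols.

\subsection{Euclidean Lattices}

Micciancio~\cite{Mic} conjectured that the covering radius problem for lattices is $\Pi_2$-hard. Haviv and Regev~\cite{HR} proved $\Pi_2$-hardness of approximation in $\ell_p$ for all sufficiently large $p$, with factor $3/2-\epsilon$ in $\ell_\infty$. Their argument does not reach $p=2$. More recently, Bennett and Ly~\cite{BL} proved $\NP$-hardness for explicit $p$ above roughly $35$, and Vallentin~\cite{Val} announced $\NP$-hardness of the exact Euclidean problem.\footnote{We quote these two 2026 preprints from memory and have not been able to compare their proofs with ours. We know of no earlier proof of Theorem~\ref{thm:codes} or Theorem~\ref{thm:lattices}.}

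\begin{theorem}[Covering Radius of Euclidean Lattices]\label{thm:lattices}
There is a constant $\gamma>1$ such that approximating the covering radius of a lattice in the Euclidean norm within $\gamma$ is $\Pi_2$-hard.
\end{theorem}

In particular, this approximation problem is both $\NP$-hard and $\mathsf{coNP}$-hard. Our constant $\gamma$ is very close to $1$.

The obstacle in the Euclidean norm is that the remotest point may be any real vector, and every coordinate contributes to its distance. We start from a product of small lattices whose remotest points we know exactly, and perturb the norm slightly. The universal player chooses among the remotest points of the product, and the existential player chooses among the nearest lattice vectors. The perturbation scores their choices. Moving the target off a remotest point gains only a second-order amount, so a constant gap survives.

\paragraph{Earlier Ideas.}
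Encoding the universal player's move with an error-correcting code comes from PCPs for alternating classes~\cite{CFLS,KL}. The two-row consistency gadget in Section~\ref{sec:tocode} is the simplest partition system from hardness proofs for Set Cover~\cite{LY}, a problem that~\cite{GMR} already used for the covering radius. Enforcing consistency along expanders is due to Papadimitriou and Yannakakis~\cite{PY}. Studying the covering radius under small perturbations of the norm is classical in the geometry of numbers; see~\cite{DSV}.

\subsection{Open Problems}

In the Euclidean norm a random point does better than the factor $2$. By a theorem of Magazinov~\cite{Mag}, the problem is in $\AM$ for every constant factor above $\sqrt3$.

\begin{question}[The Euclidean Threshold]
What is the supremum of the factors for which the Euclidean covering radius is $\Pi_2$-hard to approximate?
\end{question}

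For codes, the remaining gap lies beyond constant factors. The best known hardness is $\Omega(\log\log n)$, under a slightly stronger assumption than $\mathsf P\ne\NP$~\cite{GMR}.

\begin{question}[Large Factors for Codes]
Is it $\NP$-hard to approximate the covering radius of a linear code within $\Omega(\log n)$?
\end{question}

\subsection{Outline of the Paper}

Section~\ref{sec:prelim} defines the problems and states the known results that we use. Section~\ref{sec:codes} treats codes and Section~\ref{sec:lattices} treats lattices. These two sections can be read independently.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, $\HD$ for the Hamming distance, and $|z|$ for the Euclidean length of a vector $z$. Logarithms are binary.

\begin{definition}[Covering Radius of a Code]
Given $H\in\F_q^{m\times n}$, let $C=\{c\in\F_q^n: Hc=0\}$. Its covering radius is
$\rho(C)=\max_{x\in\F_q^n}\min_{c\in C}\HD(x,c)$.
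\end{definition}

The distance from $x$ to $C$ is the least number of columns of $H$ needed to express the \emph{syndrome} $Hx$ as a linear combination.

\begin{definition}[Covering Radius of a Lattice]
Given a rational matrix $A$ with $n$ linearly independent columns, let $\Lambda=A\Z^n$. Its covering radius is
$\mu(\Lambda)=\max_{t\in A\R^n}\min_{v\in\Lambda}|t-v|$.
\end{definition}

\emph{Approximating within $\gamma$} means distinguishing, for a given $R$, radius at most $R$ from radius greater than $\gamma R$. Hardness is under deterministic polynomial-time many-one reductions.

\paragraph{Hard Problems.}
In $\forall\exists$-SAT we are given a circuit $\varphi(x,y)$ and must decide whether for every $x$ there is a $y$ with $\varphi(x,y)=1$. This problem is $\Pi_2$-complete. For lattices we use its gap version.

\begin{lemma}[Gap $\forall\exists$-3SAT~\cite{CFLS,KL,HRT}]\label{lem:gap}
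There is $\eta>0$ such that it is $\Pi_2$-hard to distinguish the following cases for a $3$-CNF formula in variables $x,y$:
\begin{itemize}
\item (Yes) For every $x$, some $y$ satisfies all clauses.
\item (No) For some $x$, every $y$ violates at least an $\eta$ fraction of the clauses.
\end{itemize}
\end{lemma}

\paragraph{Tools.}
The reduction for codes uses three standard results. In a regular multigraph, $e(S,T)$ denotes the number of edges from $S$ to $T$, counted from their endpoints in $S$.

\begin{lemma}[Expanders, see~\cite{HLW}]\label{lem:exp}
For every $\lambda>0$ there is $D$ such that, for every $M$, one can construct in time $\poly(M)$ a $D$-regular multigraph on $[M]$, possibly with loops, in which all $S,T\subseteq[M]$ satisfy
\[
 \bigl|e(S,T)-D|S||T|/M\bigr|\le\lambda D\sqrt{|S||T|}.
\]
\end{lemma}

We call this graph a \emph{$\lambda$-expander}. If it has no edge between $S$ and $T$, then $|S||T|\le\lambda^2M^2$.

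\begin{lemma}[List Decoding~\cite{GS}]\label{lem:list}
For every fixed power of two $Q\ge4$ there is a polynomial-time encoding $\Enc\colon\{0,1\}^k\to[Q]^N$, with $N=\poly(k)$, that has the following property. Given a word in $[Q]^N$, one can list in polynomial time all $x$ for which $\Enc(x)$ agrees with the word in at least $2N/Q$ positions.
\end{lemma}

\begin{lemma}[PCPs of Proximity~\cite{BGHSV,Din}]\label{lem:pcpp}
There are $\kappa>0$ and a polynomial-time algorithm that maps a circuit $\Psi(u,y)$ to a $3$-CNF formula $F$ in the variables $u$ and auxiliary variables, with the following properties. Call $u$ \emph{valid} if $\Psi(u,y)=1$ for some $y$.
\begin{enumerate}
\item Every valid $u$ extends to a satisfying assignment of $F$.
\item For $0<\delta\le1$, if an assignment violates less than a $\kappa\delta$ fraction of the clauses, then its $u$-part differs from some valid string in at most a $\delta$ fraction of the bits.
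\end{enumerate}
\end{lemma}

The cited results are usually stated without the witness $y$. To obtain this form, apply them to the circuit that reads $y$ together with one copy of $u$ for each bit of $y$, checks that the copies are equal, and evaluates $\Psi$. Then identify the copies in the output. They make up at least half of the input, so this costs only a factor $2$ in $\kappa$.

\section{The Threshold for Linear Codes}\label{sec:codes}

We prove Theorem~\ref{thm:codes} through an intermediate problem, in which every constraint receives its own piece of the universal player's move.

\begin{definition}[Local Systems]
A \emph{$K$-local system} consists of Boolean variables and $r$ constraints, called \emph{slots}. Each slot $v$ reads at most $K$ variables and \emph{owns} a subset $U_v$ of them. The sets $U_v$ are pairwise disjoint. A \emph{challenge} $w$ is an assignment to all owned variables. An assignment $\alpha$ to all variables \emph{wins} the slot $v$ against $w$ if it satisfies $v$ and agrees with $w$ on $U_v$.
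\end{definition}

The reduction has two steps.

\paragraph{Step 1: From $\forall\exists$-SAT to a Local System.}
We build a system in which either every challenge allows almost all slots to be won, or some challenge allows almost none. The intended challenge is a matrix whose $i$-th row repeats the $i$-th symbol of $\Enc(x)$. The existential player names a short list of symbols for each row, and proves that every message consistent with these lists has a witness. A slot checks that its own symbol is on the list. For an arbitrary challenge no short list can contain all symbols, so a slot is excused if few of its neighbors carry the same symbol. On the intended challenge this excuse fails as soon as a noticeable fraction of the row is answered truthfully.

\paragraph{Step 2: From a Local System to a Code.}
Each slot receives a constant number of parity checks and columns. A syndrome specifies a challenge. A slot that is won costs one column, and any other slot costs two.

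\subsection{Constructing a Local System}

\begin{lemma}[Local Systems Are Hard]\label{lem:local}
For every $0<\epsilon<1$ there are a constant $K$ and a polynomial-time reduction from $\forall\exists$-SAT to $K$-local systems such that:
\begin{itemize}
\item If the formula is true, then against every challenge some assignment wins at least $(1-\epsilon)r$ slots.
\item If the formula is false, then against some challenge every assignment wins at most $\epsilon r$ slots.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L=\lceil 8/\epsilon^2\rceil$, let $Q\ge 8L/\epsilon$ be a power of two, and put
\[
 \delta=\frac{\epsilon}{4L^2\log Q}.
\]
Choose $\lambda>0$ with $\lambda\le\epsilon^2/8$ and $2\lambda^2/\epsilon<\kappa\delta$. Let $D$ be the degree of the $\lambda$-expanders.

Let $\varphi(x,y)$ be the input, and call $x$ \emph{good} if $\varphi(x,y)=1$ for some $y$. Encode the strings $x$ as in Lemma~\ref{lem:list}. Consider tuples $u=(u^1,\dots,u^L)$ of words in $[Q]^N$, written with $NL\log Q$ bits. Call $u$ \emph{valid} if every $x$ whose encoding agrees with some $u^\ell$ in at least $2N/Q$ positions is good. A polynomial-size circuit can verify validity: it decodes the $L$ words and checks a supplied witness for each message on the lists. Let $F$ be the formula that Lemma~\ref{lem:pcpp} produces from this circuit. Number its clauses $1,\dots,M$, and fix a $\lambda$-expander on $[M]$.

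The system has the variables of $F$, which include the bits of $u$. In addition it has the bits of a symbol $w_{i,j}\in[Q]$ for each $(i,j)\in[N]\times[M]$. There are $r=NM$ slots. The slot $(i,j)$ owns the bits of $w_{i,j}$, and it is satisfied if both of the following conditions hold:
\begin{enumerate}
\item For every neighbor $j'$ of $j$, clause $j'$ of $F$ is satisfied.
\item Either $w_{i,j}\in\{u^1_i,\dots,u^L_i\}$, or at most $\epsilon D/4$ of the $D$ edges at $j$ lead to a vertex $j'$ with $w_{i,j'}=w_{i,j}$.
\end{enumerate}
A slot reads at most $K=3D+(L+D+1)\log Q$ variables.

\begin{claim}[Completeness]
If every $x$ is good, then against every challenge some assignment wins at least $(1-\epsilon)r$ slots.
\end{claim}

\begin{proof}
Set the symbols $w_{i,j}$ as the challenge prescribes. In each row $i$, fewer than $L$ symbols occur more than $M/L$ times. Choose $u$ so that all of them appear among $u^1_i,\dots,u^L_i$. Since every $x$ is good, $u$ is valid. Extend it to a satisfying assignment of $F$. Now the first condition holds in every slot.

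Fix a row $i$, and partition $[M]$ into classes according to the symbol $w_{i,j}$. The second condition can fail only in a class $A$ of size at most $M/L$. Summing over these classes gives
\[
 \sum_A e(A,A)\le D\sum_A\Bigl(\frac{|A|^2}{M}+\lambda|A|\Bigr)
 \le DM\Bigl(\frac1L+\lambda\Bigr)\le\frac{\epsilon^2DM}{4}.
\]
Each failing slot contributes more than $\epsilon D/4$ to the left-hand side. Hence at most $\epsilon M$ slots of the row fail.
\end{proof}

\begin{claim}[Soundness]
Suppose that $x^*$ is not good, and let $c=\Enc(x^*)$. Against the challenge that prescribes $w_{i,j}=c_i$ for all $i,j$, every assignment wins at most $\epsilon r$ slots.
\end{claim}

\begin{proof}
Suppose that an assignment wins more than $\epsilon NM$ slots. Let $S_i$ be the set of $j$ for which it wins $(i,j)$. Call the row $i$ \emph{heavy} if $|S_i|\ge\epsilon M/2$. At least $\epsilon N/2$ rows are heavy.

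For a heavy row,
\[
 e(S_i,S_i)\ge D|S_i|\,(\epsilon/2-\lambda)>\epsilon D|S_i|/4.
\]
So some $j\in S_i$ has more than $\epsilon D/4$ edges into $S_i$. The assignment sets $w_{i,j'}=c_i$ for all $j'\in S_i$, because it wins these slots. The slot $(i,j)$ is therefore not excused, and $c_i\in\{u^1_i,\dots,u^L_i\}$. By averaging, some word $u^\ell$ agrees with $c$ in at least $\epsilon N/(2L)$ positions.

Next let $T$ be the set of violated clauses of $F$, and fix a heavy row $i$. By the first condition there is no edge between $S_i$ and $T$. Hence
\[
 |T|\le\frac{\lambda^2M^2}{|S_i|}\le\frac{2\lambda^2}{\epsilon}M<\kappa\delta M.
\]
By Lemma~\ref{lem:pcpp}, we can make $u$ valid by changing at most $\delta NL\log Q=\epsilon N/(4L)$ bits. After this change, $u^\ell$ still agrees with $c$ in at least $\epsilon N/(4L)\ge2N/Q$ positions. Validity now says that $x^*$ is good, a contradiction.
\end{proof}

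The two claims prove the lemma.
\end{proof}

\subsection{Reduction to the Covering Radius}\label{sec:tocode}

\begin{lemma}[From Local Systems to Codes]\label{lem:tocode}
Fix $K$, $\epsilon>0$ and a field $\F_q$. From a $K$-local system with $r$ slots one can construct in polynomial time a parity-check matrix $H$, with a bounded number of nonzero entries in each row and column, whose code $C$ satisfies:
\begin{itemize}
\item If against every challenge some assignment wins at least $(1-\epsilon)r$ slots, then $\rho(C)\le(1+\epsilon)r$.
\item If against some challenge every assignment wins at most $\epsilon r$ slots, then $\rho(C)\ge(2-2\epsilon)r$.
\end{itemize}
\end{lemma}

\begin{proof}
For each variable $z$, let $O_z$ be the set of slots that read $z$. Place an $(\epsilon/K)$-expander on $O_z$, delete its loops, and orient the other edges arbitrarily. We call these edges the \emph{links} of $z$.

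The matrix $H$ has three kinds of rows:
\begin{itemize}
\item one \emph{challenge row} for each owned variable;
\item two \emph{flag rows} for each slot;
\item two \emph{link rows}, numbered $0$ and $1$, for each link.
\end{itemize}
The \emph{rows of a slot} $v$ are the challenge rows of $U_v$, the flag rows of $v$, and the rows of all links incident to $v$. Their number is bounded by a constant.

Consider a link of $z$. If its tail gives $z$ the value $b$, we say that the tail \emph{controls} row $b$ of the link. If its head gives $z$ the value $b$, the head controls row $1-b$. So the two ends control different rows exactly when they agree on $z$.

For each slot $v$ we add the following columns, all supported on the rows of $v$.
\begin{itemize}
\item \emph{Honest columns.} For each assignment $\beta$ to the variables of $v$ that satisfies $v$, add every vector with these two properties. The challenge row of $z\in U_v$ is nonzero exactly when $\beta(z)=1$, and every link row that $v$ does not control under $\beta$ is zero. The flag rows and the controlled link rows are unrestricted.
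\item \emph{Wild columns.} Add every vector that is zero in at least one of the two flag rows of $v$.
\end{itemize}
Each slot has a constant number of columns, and each row belongs to at most two slots. This gives the sparsity of $H$. Both kinds of columns are closed under multiplication by nonzero scalars, so we may treat linear combinations of columns as sums.

\begin{claim}[Completeness]
Under the first hypothesis, every vector $s$ indexed by the rows is a sum of at most $(1+\epsilon)r$ columns.
\end{claim}

\begin{proof}
Let $w$ be the challenge that sets $z=1$ exactly when $s$ is nonzero in the challenge row of $z$. Take an assignment $\alpha$ that wins at least $(1-\epsilon)r$ slots against $w$. Under $\alpha$, every link row is controlled by exactly one end of its link. We can thus write $s=\sum_v s_v$, where $s_v$ agrees with $s$ on the challenge rows of $v$, the flag rows of $v$, and the link rows controlled by $v$, and is zero elsewhere.

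If $\alpha$ wins $v$, then $s_v$ is an honest column. Otherwise $s_v$ is the sum of two wild columns: one contains only its first flag entry, and the other contains the rest.
\end{proof}

\begin{claim}[Soundness]
Under the second hypothesis, some syndrome needs at least $(2-2\epsilon)r$ columns.
\end{claim}

\begin{proof}
Let $w^*$ be the hard challenge. Let $s^*$ equal $w^*$ on the challenge rows and $1$ on all other rows. The wild columns span the whole space, so $s^*$ is a syndrome. Consider any way of writing it as a sum of columns.

Only columns of $v$ meet the flag rows of $v$, so every slot contributes at least one column. Let $S$ be the set of slots that contribute exactly one. For $v\in S$ this column has two nonzero flags, so it is honest. Let $\beta_v$ be a satisfying assignment that gives rise to it. No other slot meets the challenge rows of $U_v$, so $\beta_v$ agrees with $w^*$ on $U_v$.

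Suppose that a link of $z$ joins $v,v'\in S$ with $\beta_v(z)\ne\beta_{v'}(z)$. Then both ends control the same row. The other row of the link is zero in both columns, and no other slot meets it. This is impossible, since $s^*$ is $1$ there.

Hence the expander on $O_z$ has no edge between the sets
\[
 \{v\in S\cap O_z:\beta_v(z)=0\}\quad\text{and}\quad\{v\in S\cap O_z:\beta_v(z)=1\}.
\]
The smaller of them has size at most $(\epsilon/K)|O_z|$. Let $\alpha(z)$ be the value belonging to the larger one, breaking ties arbitrarily. The number of slots $v\in S$ for which $\beta_v$ disagrees with $\alpha$ somewhere is at most
\[
 \frac{\epsilon}{K}\sum_z|O_z|\le\epsilon r.
\]
All other slots of $S$ are won by $\alpha$ against $w^*$, so there are at most $\epsilon r$ of them. Therefore $|S|\le2\epsilon r$, and the sum has at least $2r-|S|\ge(2-2\epsilon)r$ terms.
\end{proof}

The two claims give the two bounds on $\rho(C)$.
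\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Theorem~\ref{thm:codes}]
We may assume $\epsilon<1$. Apply Lemmas~\ref{lem:local} and~\ref{lem:tocode} with $\epsilon'=\epsilon/4$, and put $R=(1+\epsilon')r$. A true formula gives $\rho(C)\le R$. A false formula gives
\[
 \rho(C)\ge(2-2\epsilon')r>(2-4\epsilon')R=(2-\epsilon)R.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:guess}]
Run such an algorithm a constant number of times on an instance from Theorem~\ref{thm:codes}. Use the oracle to test whether one of the outputs has distance greater than $R$ from the code. This never happens if $\rho(C)\le R$, and it happens with probability at least $2/3$ if $\rho(C)>(2-\epsilon)R$. Hence $\Pi_2\subseteq\BPP^{\NP}$, which collapses the polynomial hierarchy to $\BPP^{\NP}$.
\end{proof}

\section{Euclidean Lattices via Perturbation}\label{sec:lattices}

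We now prove Theorem~\ref{thm:lattices}. The lattice is a product of blocks of dimension $1$ and $4$, equipped with a perturbed norm. We again proceed in two steps.

\paragraph{Step 1: From a Covering Radius to a Finite Game.}
Each block has a few classes of remotest points, called holes. One player selects a class in every block, and the other answers with a shortest vector of each class. We show that the perturbation changes the squared covering radius by the value of this game, up to a small error.

\paragraph{Step 2: Encoding the Formula.}
The one-dimensional block has a single class, with two shortest vectors, so it acts as an existential variable. The four-dimensional block has three classes. Two of them encode the values of a universal variable, and we make the third unattractive.

\subsection{The Two Blocks}

A \emph{Boolean block} is $\R$ with the lattice $2\Z$. Its \emph{holes} are the odd integers. They form one coset of the lattice, with shortest vectors $\pm1$.

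A \emph{quantifier block} is $\R^4$ with a scaled copy of the lattice $D_4$,
\[
 \Gamma=\{z\in2\Z^4: z_1+z_2+z_3+z_4\equiv0\pmod 4\}.
\]
Its \emph{holes} are the points of the following three cosets of $\Gamma$.
\begin{itemize}
\item The \emph{axis coset} is $2\Z^4\setminus\Gamma$. Its shortest vectors are $\pm2e_1,\dots,\pm2e_4$.
\item The \emph{positive coset} consists of the vectors with odd entries whose sum is $0$ modulo $4$. Its shortest vectors are the $z\in\{\pm1\}^4$ with $z_1z_2z_3z_4=1$.
\item The \emph{negative coset} consists of the vectors with odd entries whose sum is $2$ modulo $4$. Its shortest vectors are the $z\in\{\pm1\}^4$ with $z_1z_2z_3z_4=-1$.
\end{itemize}
Every coset of holes is closed under $z\mapsto-z$. Let $m$ denote the squared length of its shortest vectors. Thus $m=1$ in a Boolean block and $m=4$ in a quantifier block.

The next lemma says that the squared distance to the lattice falls at least \emph{linearly} as we move away from the holes.

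\begin{lemma}[Holes Are Sharp]\label{lem:sharp}
In either block, every point $t$ can be written as $t=h+d$, where $h$ is a hole and the squared distance from $t$ to the lattice is at most $m-|d|$.
\end{lemma}

\begin{proof}
Let $h$ be a hole nearest to $t$. In a Boolean block $|d|\le1$, and the squared distance is $(1-|d|)^2\le1-|d|$.

For a quantifier block we first use symmetry. Negating one coordinate preserves $\Gamma$ and the axis coset, and exchanges the other two cosets. The orthogonal involution
\[
 \frac12\begin{pmatrix}1&1&1&1\\1&-1&1&-1\\1&1&-1&-1\\1&-1&-1&1\end{pmatrix}
\]
also preserves $\Gamma$. It exchanges $2e_1$ with $(1,1,1,1)$ and fixes $(1,1,1,-1)$, so it exchanges the axis and positive cosets and preserves the negative one. We may therefore assume that $h$ lies in the axis coset.

For every $s\in\{\pm1\}^4$ the point $h+s$ is a hole. So $|d|^2\le|d-s|^2$, that is, $\langle d,s\rangle\le2$. Hence $\|d\|_1\le2$ and $|d|^2\le2\|d\|_\infty$. All the points $h\pm2e_k$ lie in $\Gamma$, and choosing the closest one gives
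\[
 \dist(t,\Gamma)^2\le4-4\|d\|_\infty+|d|^2\le4-2\|d\|_\infty\le4-|d|.\qedhere
\]
\end{proof}

\subsection{Perturbing the Norm}

Let $\Lambda_0=\Lambda_1\times\dots\times\Lambda_B$ be a product of blocks. In this subsection $z_i$ denotes the part of a vector $z$ in block $i$, and $m_i\in\{1,4\}$ is the value of $m$ for that block.

Let $f_1,\dots,f_J$ be linear forms. Each is a sum of between one and six \emph{terms}, where a term is a coordinate or its negative, and repetitions are allowed. Let $w_i$ be the total number of terms from block $i$. Assume that all $w_i$ are positive, and put $W=\sum_iw_i$. For a positive integer $T$ define
\[
 P(z)=\sum_{j=1}^Jf_j(z)^2,
 \qquad
 \mathcal Q(z)=T\sum_{i=1}^Bw_i|z_i|^2+P(z).
\]
Let $A$ be the integer linear map that outputs $Tw_i$ copies of $z_i$ for every $i$, followed by the values $f_j(z)$. It is injective, and $|Az|^2=\mathcal Q(z)$. The Euclidean lattice $\Lambda=A\Lambda_0$ therefore satisfies
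\[
 \mu(\Lambda)^2=\max_t\ \min_{z\in t+\Lambda_0}\mathcal Q(z).
\]

For a tuple $h=(h_1,\dots,h_B)$ of holes, let $V(h)$ be the set of vectors $v$ such that each $v_i$ is a shortest vector of $h_i+\Lambda_i$. The value of the game is
\[
 \val=\max_h\ \min_{v\in V(h)}P(v).
\]

\begin{lemma}[Perturbation]\label{lem:perturb}
Let $T\ge324$, and put $Z_0=T\sum_iw_im_i$ and $c=2\cdot324^2$. Then
\[
 Z_0+\val\ \le\ \mu(\Lambda)^2\ \le\ Z_0+\val+\frac{cW}{T}.
\]
\end{lemma}

\begin{proof}
For the lower bound, take a tuple $h$ that attains $\val$, and let $z\in h+\Lambda_0$. Let $I$ be the set of blocks in which $z_i$ is not a shortest vector of its coset. All coordinates are integers, so $|z_i|^2\ge m_i+1$ for $i\in I$. Replace these parts by shortest vectors to obtain $v\in V(h)$.

At most $\sum_{i\in I}w_i$ forms change their value. The coordinates of $v$ have absolute value at most $2$, so each of these forms has $f_j(v)^2\le144$. Therefore
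\[
 \mathcal Q(z)\ge Z_0+T\sum_{i\in I}w_i+P(z)
 \ge Z_0+(T-144)\sum_{i\in I}w_i+P(v)\ge Z_0+\val.
\]

For the upper bound, let $t$ be arbitrary and write $t_i=h_i+d_i$ as in Lemma~\ref{lem:sharp}. Choose $v\in V(h)$ with $P(v)\le\val$. Put $\theta=324/T\le1$, and call a block \emph{near} if $|d_i|\le\theta$ and \emph{far} otherwise. We define two vectors $z^+,z^-\in t+\Lambda_0$:
\begin{itemize}
\item In a near block, let $z_i^\pm=\pm v_i+d_i$. Both vectors lie in $t_i+\Lambda_i$, because the coset of $h_i$ is closed under negation.
\item In a far block, let $z_i^+=z_i^-$ be a shortest vector of $t_i+\Lambda_i$.
\end{itemize}
All coordinates of $z^\pm$ have absolute value at most $3$. We bound each part of $\mathcal Q$ on average over the two signs.
\begin{enumerate}
\item In a near block, the average of $|z_i^\pm|^2$ is $m_i+|d_i|^2\le m_i+\theta^2$.
\item In a far block, $|z_i^\pm|^2\le m_i-\theta$ by Lemma~\ref{lem:sharp}.
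\item If $f_j$ involves only near blocks, the average of $f_j(z^\pm)^2$ is $f_j(v)^2+f_j(d)^2\le f_j(v)^2+36\theta^2$.
\item Every other form has $f_j(z^\pm)^2\le18^2=324$. There are at most $\sum_{i\text{ far}}w_i$ such forms.
\end{enumerate}
Adding these bounds gives
\[
 \frac{\mathcal Q(z^+)+\mathcal Q(z^-)}2
 \le Z_0+P(v)+T\theta^2W+36\theta^2J+(324-T\theta)\sum_{i\text{ far}}w_i.
\]
The last summand is zero. Since $J\le W$ and $T\ge36$, the right-hand side is at most $Z_0+\val+2T\theta^2W=Z_0+\val+cW/T$. One of $z^+$ and $z^-$ meets this bound.
\end{proof}

\subsection{Encoding the Formula}

Take an instance from Lemma~\ref{lem:gap} with $M$ clauses. We may assume that every variable occurs, and, by repeating literals, that every clause has exactly three literals. We represent true by $1$ and false by $-1$. Let $U\le3M$ be the total number of occurrences of universal variables.

We use the following blocks:
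\begin{itemize}
\item a Boolean block with coordinate $o$, which serves as a reference sign;
\item a Boolean block with coordinate $y$ for each existential variable $y$;
\item two Boolean blocks with coordinates $a_C,b_C$ for each clause $C$;
\item a quantifier block with coordinates $x_1,x_2,x_3,x_4$ for each universal variable $x$.
\end{itemize}
A literal stands for the term $\pm y$ or $\pm x_1$, with the minus sign if it is negated. For each clause $C$ with literals $\ell_1,\ell_2,\ell_3$ we add the \emph{clause form}
\[
 \ell_1+\ell_2+\ell_3+a_C+b_C-o.
\]
For each \emph{occurrence} of a universal variable $x$ we add a separate copy of the four \emph{occurrence forms}
\[
 x_2-o,\qquad x_3-o,\qquad x_4-o,\qquad 3x_1,
\]
where $3x_1$ counts as three terms. The total number of terms is $W=6M+9U\le33M$.

\begin{claim}[Completeness]\label{clm:yes}
In the Yes case, $\val\le9U$.
\end{claim}

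\begin{proof}
Let $h$ be any tuple of holes. We define $v\in V(h)$ and a truth assignment together. Set $o=1$. For each universal variable $x$, distinguish two cases.
\begin{itemize}
\item If its hole lies in the positive or negative coset, let $\sigma\in\{\pm1\}$ be the sign of that coset. Give $x$ the truth value $\sigma$, and choose the vector $(\sigma,1,1,1)$.
\item If its hole lies in the axis coset, give $x$ the value true, and choose the vector $(0,2,0,0)$.
\end{itemize}
Choose values of the existential variables that satisfy all clauses. In every clause the three truth values of the literals sum to $-1$, $1$ or $3$. Choose $a_C,b_C\in\{\pm1\}$ so that this sum plus $a_C+b_C$ equals $1$.

An occurrence of a variable of the first kind contributes exactly $9$ to $P(v)$ through its occurrence forms. An occurrence of the second kind contributes $3$. The form of a clause with $k\le3$ occurrences of the second kind has absolute value at most $k$, so it contributes at most $k^2\le3k$. We charge $3$ to each of these occurrences. Now every occurrence is charged at most $9$, and $P(v)\le9U$.
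\end{proof}

\begin{claim}[Soundness]\label{clm:no}
In the No case, $\val\ge9U+4\eta M$.
\end{claim}

\begin{proof}
Fix an assignment to the universal variables that witnesses the No case, and write $\sigma_x\in\{\pm1\}$ for the value of $x$. In the block of $x$, choose a hole in the positive or negative coset according to $\sigma_x$. Let $v\in V(h)$. All coordinates of $v$ are $\pm1$, and $x_1x_2x_3x_4=\sigma_x$ for every $x$. Negating $v$ preserves both $V(h)$ and $P$, so we may assume $o=1$.

The forms $3x_1$ contribute exactly $9U$. The coordinates $y$ define an assignment to the existential variables. Together with $\sigma$, it violates at least $\eta M$ clauses. Let $C$ be one of them.
\begin{itemize}
\item Suppose that $x_1=\sigma_x$ for every universal variable $x$ in $C$. Then the clause form of $C$ is at most $-3+2-1=-2$, so it contributes at least $4$.
\item Otherwise some $x$ in $C$ has $x_1\ne\sigma_x$. Then $x_2x_3x_4=-1$, so $x_k=-1$ for some $k\in\{2,3,4\}$. The form $x_k-o$ of that occurrence contributes $4$.
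\end{itemize}
Different clauses are charged to different forms, which proves the claim.
\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Theorem~\ref{thm:lattices}]
We may assume that $\eta\le1$ is rational. Let $T=\lceil33c/\eta\rceil$, which is a constant larger than $324$. Then $cW/T\le\eta M$. A basis of the lattice $\Lambda=A\Lambda_0$ can be written down in polynomial time, and so can the integer
\[
 Z=Z_0+9U\le(132T+27)M.
\]
By Lemma~\ref{lem:perturb} and Claims~\ref{clm:yes} and~\ref{clm:no},
\[
 \mu(\Lambda)^2\le Z+\eta M\quad\text{in the Yes case},
 \qquad
 \mu(\Lambda)^2\ge Z+4\eta M\quad\text{in the No case}.
\]
Choose a rational $R$ with $Z+\eta M\le R^2\le Z+2\eta M$. Then $\mu(\Lambda)\le R$ in the Yes case. In the No case $\mu(\Lambda)>\gamma R$, for the constant
\[
 \gamma=\sqrt{1+\frac{\eta}{132T+29}}>1.\qedhere
\]
\end{proof}

The lattice above has smaller rank than its ambient dimension, but this is not essential. Its Gram matrix has polynomially bounded entries, and its smallest eigenvalue is bounded below by a positive constant. Rounding a Cholesky factor to polynomial precision gives a full-rank rational lattice in which all lengths are the same up to a factor $1+o(1)$. So Theorem~\ref{thm:lattices} also holds for full-rank lattices, with a slightly smaller $\gamma$.

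\end{document}
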